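\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}

\title{Scalar-flat K\"ahler metrics on toric resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every K\"ahler class on a toric resolution of an isolated cyclic quotient singularity of dimension at least three contains a scalar-flat ALE K\"ahler metric. It follows that every isolated quotient singularity of dimension three has a scalar-flat ALE K\"ahler resolution.
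\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A K\"ahler manifold $(X,\omega)$ of complex dimension $n$ is scalar-flat if
\[
\Ric(\omega)\wedge\omega^{n-1}=0 .
\]
Let $\Gamma\subset U(n)$ be a finite group acting freely on $\C^n\setminus\{0\}$, and let $X\to\C^n/\Gamma$ be a resolution. Resolutions will always be non-trivial, and isomorphisms away from the origin. A K\"ahler metric on $X$ is asymptotically locally Euclidean (ALE) if it converges to the flat metric at a polynomial rate. Scalar-flat ALE metrics model the bubbles that form when K\"ahler metrics of constant scalar curvature degenerate to an orbifold. Conversely, Arezzo--Pacard \cite{AP} use them to desingularize such orbifolds. Their theorem takes the ALE metric as a hypothesis, which raises the following problem.

\begin{ques}\label{q}
Does every isolated quotient singularity $\C^n/\Gamma$ have a resolution with a scalar-flat ALE K\"ahler metric? Which resolutions and which K\"ahler classes occur?
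\end{ques}

Much is known for $n=2$. Kronheimer \cite{Kr} treated $\Gamma\subset SU(2)$, and LeBrun \cite{LeB} the groups of scalar matrices. Toric scalar-flat surfaces are governed by a linear equation, found by Joyce \cite{J95}. It was used by Calderbank--Singer \cite{CS} to handle all cyclic groups, and by Abreu--Sena-Dias \cite{ASD} to handle all strictly unbounded toric surfaces. Lock--Viaclovsky \cite{LV} obtained the remaining groups by gluing.

For $n\geq3$ the linear reduction is lost. On a crepant resolution one can solve the complex Monge--Amp\`ere equation instead. This was done by Joyce \cite{J00}, and for resolutions of other cones by van Coevering \cite{vC}; see Liu \cite{Liu} for a recent and very general existence theorem. However, a crepant resolution can exist only if $\Gamma\subset SU(n)$. The Calabi ansatz gives metrics on the line bundles $\mathcal O_{\mathbb P^{n-1}}(-k)$ \cite{Sim,HS}. The work closest to ours is that of Apostolov--Rollin \cite{AR}. They found explicit orbifold metrics on weighted blow-ups, and glued these to obtain smooth metrics for certain cyclic groups. Gluing reaches only special resolutions, and only classes near the boundary of the K\"ahler cone. To our knowledge, even the first part of Question~\ref{q} has remained open for cyclic groups in dimension three.

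Our main theorem answers both parts in the toric case.

\begin{thm}\label{thm:ALE}
Let $n\geq3$, let $\Gamma\subset U(n)$ be a finite cyclic group acting freely on $\C^n\setminus\{0\}$, and let $X\to\C^n/\Gamma$ be a toric resolution. Then every K\"ahler class of $X$ contains a complete, torus invariant, scalar-flat K\"ahler metric $\omega$. Outside a compact set,
\begin{equation}\label{eq:exp}
\omega=\ddb\big(|z|^2+a|z|^{4-2n}+O(|z|^{3-2n})\big)
\end{equation}
for some $a\in\R$, with the corresponding bounds on all derivatives.
\end{thm}

Projective toric resolutions always exist, so every isolated cyclic quotient singularity has a scalar-flat ALE resolution. In some dimensions this implies the same for all groups.

\begin{thm}\label{thm:prime}
Let $n=3$, or more generally let $n$ be an odd prime. For every finite group $\Gamma\subset U(n)$ acting freely on $\C^n\setminus\{0\}$, some resolution of $\C^n/\Gamma$ carries a complete scalar-flat K\"ahler metric satisfying \eqref{eq:exp}.
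\end{thm}

The flat cone can also be replaced by any toric scalar-flat cone.

\begin{thm}\label{thm:AC}
Let $(Y,\omega_Y)$ be a toric scalar-flat K\"ahler cone of dimension $n\geq 3$, with smooth link and radius function $r$. Let $X\to Y$ be a toric resolution. Then every compactly supported K\"ahler class of $X$ contains a complete, torus invariant, scalar-flat K\"ahler metric. Outside a compact set it equals $\omega_Y+\ddb\phi$, where $|\nabla^k\phi|=O(r^{2-n-k+\epsilon})$ for all $k\geq0$ and $\epsilon>0$.
\end{thm}

By \cite{FOW,CFO}, this applies to every isolated $\mathbb Q$-Gorenstein toric singularity. We do not treat classes without compact support, which do not occur in Theorem~\ref{thm:ALE}, or non-abelian groups in composite dimensions.

The proofs take place on the moment polyhedron $P$ of $X$, about which we assume the following.

\begin{assumption}\label{ass}
The cone $\cC=\{y\in\R^n:\ell_i(y):=\langle\nu_i,y\rangle\geq0,\ 1\leq i\leq d_0\}$ is the moment cone of $(Y,\omega_Y)$, and
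\[
P=\{y\in\cC:\ \ell_j(y):=\langle\nu_j,y\rangle-c_j\geq0,\ \ d_0<j\leq d\}
\]
is a Delzant polyhedron with primitive facet normals $\nu_1,\dots,\nu_d$. Here $d>d_0$, and for $j>d_0$ we have $c_j>0$ and $\nu_j\in\operatorname{int}\cC^*$.
\end{assumption}

We must solve Abreu's equation
\begin{equation}\label{eq:abreu}
\sum_{i,j}\frac{\partial^2u^{ij}}{\partial y_i\partial y_j}=0,\qquad (u^{ij})=(D^2u)^{-1},
\end{equation}
on $P$, with Guillemin boundary conditions. Our plan comes from the construction of toric shrinking K\"ahler--Ricci solitons by Collins--Huang--Tong--Xu \cite{CHTX}. They exhaust an unbounded polyhedron by compact labelled polytopes $P_R$ and solve their equation on each. They obtain H\"older bounds from integral bounds on the gradient, and show that sections of the Legendre dual potential cannot escape to infinity. They then replace Yau's global estimates by maximum principles, on these sections and near the faces, whose constants do not depend on $R$. We carry out this plan for the fourth order equation \eqref{eq:abreu}. Three things have to be supplied:
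\begin{itemize}
\item an integral estimate independent of $R$, which in \cite{CHTX} comes from the theory of moment measures;
\item a bound for the potential up to the boundary of $P_R$;
\item a version of the estimates of Chen--Cheng \cite{CC} that can be proved on a single section.
\end{itemize}

For the first we write down a non-negative matrix field which solves \eqref{eq:abreu} in place of $(u^{ij})$, but is not an inverse Hessian. The use of such fields goes back to Donaldson \cite{D02}. One exists for every $P$, and this is why our theorems need no stability condition. For the second we localize the $L^\infty$ argument of Donaldson \cite{D09}, using the confinement of sections. For the third we combine a differential inequality of Chen--Cheng with a mean value inequality on sections.

Section~\ref{sec:back} fixes notation and describes the truncation. Sections~\ref{sec:energy}, \ref{sec:C0} and~\ref{sec:C2} contain the three estimates. In Section~\ref{sec:exist} we solve \eqref{eq:abreu}. Section~\ref{sec:asym} determines the behaviour at infinity and proves Theorems~\ref{thm:ALE} and~\ref{thm:AC}. Theorem~\ref{thm:prime} is proved in Section~\ref{sec:prime}.

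\section{Background}\label{sec:back}

\subsection{Symplectic potentials}
We recall the theory of Guillemin and Abreu \cite{Gu,Ab,ACGT}. Let $\Pi=\{\ell_i\geq0\}$ be a simple polyhedron with facets $F_i$ and integral normals $\nu_i=d\ell_i$. It defines a toric orbifold. On the open orbit $(\C^*)^n$, an invariant K\"ahler form is $\omega=\ddb\varphi(x)$, where $x_i=\log|w_i|^2$. The moment map is $y=\nabla\varphi$, and it pushes $\omega^n$ forward to a constant multiple of $dy$. The Legendre transform $u=\varphi^*$ is a \emph{symplectic potential}. This means that $u-\sum\ell_i\log\ell_i$ is smooth up to the boundary, and that $u$ has positive definite Hessian on the interior of $\Pi$ and of each face. Conversely, a symplectic potential whose gradient maps onto $\R^n$ defines an invariant K\"ahler metric.

We write $U=D^2u$. For symmetric matrix fields, put $H:K=\tr(HK)$ and $S(H)=-\sum\partial_i\partial_jH^{ij}$. Abreu's formula is $\tr_\omega\Ric(\omega)=S(U^{-1})$. Call $H$ \emph{admissible} if it is smooth up to the boundary and
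\[
H\nu_i=0,\qquad \dv(H\nu_i)=1\qquad\text{on each }F_i .
\]
The field $U^{-1}$ is admissible. So is a convex combination of admissible fields with smooth coefficients. Let $d\sigma$ be the Euclidean measure on $F_i$ divided by $|\nu_i|$. For admissible $H$ and $g\in C_c^\infty(\R^n)$, two integrations by parts give
\begin{equation}\label{eq:ibp}
\int_\Pi H:D^2g\,dy=\int_{\partial\Pi}g\,d\sigma-\int_\Pi S(H)g\,dy .
\end{equation}

\begin{lem}\label{lem:compete}
Let $\Pi$ be compact, let $u$ be a symplectic potential, and let $\tilde u\leq u$ be continuous and convex. Then
\[
\int_{\partial\Pi}(u-\tilde u)\,d\sigma-\int_\Pi S(U^{-1})(u-\tilde u)\,dy\leq n\,|\{\tilde u<u\}| .
\]
\end{lem}
\begin{proof}
Let $\mathcal L(g)$ be the right side of \eqref{eq:ibp} for $H=U^{-1}$. The identity also holds for $g=u$ \cite[\S3.3]{D02}, so $\mathcal L(u)=n|\Pi|$. Approximating $\tilde u$ uniformly by smooth convex functions gives $\mathcal L(\tilde u)\geq\int_{\operatorname{int}\Pi}U^{-1}:D^2\tilde u$. The measure $D^2\tilde u$ is non-negative, and its density equals $U$ almost everywhere on $\{\tilde u=u\}$. Thus $\mathcal L(\tilde u)\geq n|\{\tilde u=u\}|$.
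\end{proof}

\subsection{Toric cones and their resolutions}
Let $\xi\in\operatorname{int}\cC^*$ be the Reeb vector of $\omega_Y$, and put $s(y)=\langle\xi,y\rangle=r^2/2$. The cone metric is given by a function $u_\cC$ which is a symplectic potential away from the vertex and satisfies
\[
u_\cC(\rho y)=\rho\,u_\cC(y)+(\rho\log\rho)\,s(y),\qquad\rho>0;
\]
see \cite{MSY}. Differentiation and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cone}
U_\cC\,y=\xi,\qquad U_\cC\geq\frac{\xi\otimes\xi}{s},\qquad U_\cC^{-1}\geq\frac{y\otimes y}{s}.
\end{equation}
By hypothesis $S(U_\cC^{-1})=0$.

A toric resolution $X\to Y$ corresponds to a subdivision of $\cC^*$ with new rays $\nu_{d_0+1},\dots,\nu_d$ in its interior. Every class in $H^2(X,\R)$ has the form $-2\pi\sum c_i[D_i]$, where the $D_i$ are the invariant divisors. It is compactly supported if one can take $c_i=0$ for $i\leq d_0$. When $Y=\C^n/\Gamma$ we have $d_0=n$, and this is always possible. A K\"ahler class is positive on the compact invariant curves, so its support function is strictly convex \cite[Chapters 6 and 7]{CLS}. Hence a compactly supported K\"ahler class gives a polyhedron $P$ as in Assumption~\ref{ass}, whose toric variety is $X$.

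Scaling the class, we assume that $\ell_j>0$ on $\cC\cap\{s\geq1/2\}$ for $j>d_0$. Then $\ell_j\geq c_js$ on $\cC\cap\{s\geq1\}$. Note also that $s$ has a positive lower bound on $P$.

\subsection{Truncation of the polyhedron}
Fix an integral vector $\zeta\in\operatorname{int}\cC^*$. Let $R$ be a large power of $2$. Put $\ell_0=a_0R-\langle\zeta,y\rangle$, where the constant $a_0$ is chosen so that $\ell_0\geq R$ on $\cC\cap\{s\leq R\}$. The polytope $P_R=P\cap\{\ell_0\geq0\}$ is simple, and defines a compact toric orbifold $X_R\supset X$. For $\rho\geq1$ set
\[
Q_\rho=P_R\cap\{s\leq\rho\}\quad\text{if }\rho<R,\qquad Q_\rho=P_R\quad\text{if }\rho\geq R .
\]

Fix a convex function $\beta$ on $[0,\infty)$ which vanishes on $[1,\infty)$, and for which $\beta(\tau)-\tau\log\tau$ is smooth. Define
\[
v_\infty=u_\cC+\sum_{j>d_0}c_j\,\beta(\ell_j/c_j),\qquad v=v_\infty+R\,\beta(\ell_0/R).
\]
These are symplectic potentials on $P$ and $P_R$. Denote their metrics by $\omega_\infty$ and $\omega_v$, and put $V=D^2v$. We have $\omega_\infty=\omega_Y$ where $s\geq1$, and $\omega_v=\omega_\infty$ where $s\leq R$.

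\medskip
\noindent\textbf{Convention.} Constants $c,C>0$ depend only on $P$, $u_\cC$ and fixed auxiliary choices. They do not depend on $R$ or on the solution being estimated. We write $g\asymp g'$ for $cg\leq g'\leq Cg$.
\medskip

Let $\dd(y)$ be the Euclidean distance to $\partial P_R$. By homogeneity and \eqref{eq:cone},
\begin{equation}\label{eq:v}
|v-s\log s|\leq Cs,\qquad v-s\log s\text{ is convex},\qquad \frac cs\leq V\leq\frac C{\dd}.
\end{equation}

\subsection{Local complexification at each scale}\label{sec:chart}
We use charts like those in \cite[\S2]{CHTX}, rescaled according to the distance from the origin. For $y_0\in\operatorname{int}P_R$ put
\[
\rho=\min\{R,\max\{1,s(y_0)\}\},\qquad I=\{i:\ell_i(y_0)<\delta_0\rho\}.
\]
Thus $\rho\asymp s(y_0)$. The point $y_0/\rho$ lies in one of three fixed compact sets, according as $\rho=1$, $1<\rho<R$ or $\rho=R$. So for a small fixed $\delta_0$, the facets $F_i$ with $i\in I$ have a common point. Extend their normals to a basis $n_1,\dots,n_n$ of $\R^n$ consisting of integral vectors, making one choice for each $I$. Let $e_1,\dots,e_n$ be the dual basis. For a fixed $\delta_1>0$,
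\begin{equation}\label{eq:room}
y_0+\delta_1\rho e_a\in P_R\ \text{ for all }a,\qquad y_0-\delta_1\rho e_a\in P_R\ \text{ for }a>|I| .
\end{equation}
The \emph{chart at $y_0$} is $\mathcal U_I=\C^{|I|}\times(\C^*)^{n-|I|}$, mapped to $X_R$ by the monomial map for which
\[
\log|z_a|^2=\langle x-\xi\log\rho,\,e_a\rangle .
\]
Orbifold K\"ahler metrics on $X_R$ pull back to smooth K\"ahler metrics on $\mathcal U_I$.

\begin{lem}\label{lem:chart}
On a fixed compact subset of $\mathcal U_I$, the metric $\rho^{-1}\omega_v$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives. The moment map $y'$ of $\omega_v$ satisfies $s(y')\asymp\rho$ there.
\end{lem}
\begin{proof}
For $\rho=1$ and large $R$, the metric is the fixed metric $\omega_\infty$. For $\rho=R$ and large $R$, it is the fixed metric with potential $u_\cC+\beta(a_0-\langle\zeta,y\rangle)$, away from the vertex. Otherwise $I$ defines a non-zero face of $\cC$, and the moment map of $\omega_Y$ sends the compact set into some region $\{1/D\leq s\leq D\}$. If $D\leq\rho\leq R/D$, the metric is exactly $\omega_Y$. The remaining values of $\rho$ differ from $1$ or $R$ by a bounded factor. Finally, for each fixed $R$ the charts form a compact family.
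\end{proof}

\subsection{Reduction to Abreu's equation}
The existence statements in Theorems~\ref{thm:ALE} and~\ref{thm:AC} reduce to the following.

\begin{thm}\label{thm:main}
Let $n\geq3$ and let $P$ satisfy Assumption~\ref{ass}. There is an invariant $\phi\in C^\infty(X)$ such that $\omega=\omega_\infty+\ddb\phi$ is a scalar-flat K\"ahler metric, so that its symplectic potential solves \eqref{eq:abreu}. With $s$, $\nabla$ and all norms taken with respect to $\omega_\infty$,
\[
\omega\asymp\omega_\infty,\qquad|\nabla^k\phi|\leq C_k\,s^{1-k/2},\qquad\int_{\{s\leq\rho\}}|\phi|\,\omega_\infty^n\leq C\rho^{1+n/2}\quad(\rho\geq1).
\]
\end{thm}

\section{The Energy Estimate}\label{sec:energy}

\subsection{A formal solution}
For a symmetric matrix $E$, let $|E|_V$ be the operator norm of $V^{1/2}EV^{1/2}$. In the next lemma, $V$ and $\dd$ refer to $v_\infty$ and $P$. Let $\sigma'$ be the restriction of $\sigma$ to $\partial P\cap\{s\leq1\}$.

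\begin{lem}\label{lem:formal}
There is a matrix field $H$ on $P$ with $0\leq H\leq CV^{-1}$ and
\[
\int_PH:D^2g\,dy=\int_{\partial P}g\,d\sigma\qquad\text{for all }g\in C^\infty_c(\R^n).
\]
On $\{s\geq2\}$ it is admissible, and
\[
|H-V^{-1}|_V\leq Cs^{1-n},\qquad|D^k(H-V^{-1})|\leq C_ks^{2-n-k}.
\]
\end{lem}
\begin{proof}
We take $H=H'+H''$, where $H'$ accounts for $\sigma-\sigma'$ and $H''$ for $\sigma'$.

The first field comes from the Calabi ansatz with a cusp at $s=1$; compare \cite{HS}. Put $H'=0$ for $s<1$. For $s\geq1$ put
\[
H'=U_\cC^{-1}-\big(ns^{-n}-(n-1)s^{-n-1}\big)\,y\otimes y
=\Big(U_\cC^{-1}-\frac{y\otimes y}s\Big)+\Theta(s)\frac{y\otimes y}{s^2},
\]
where $\Theta(s)=s^{1-n}(s^n-ns+n-1)\geq0$. By \eqref{eq:cone} we have $0\leq H'\leq V^{-1}$. For any function $\psi$,
\[
\sum\partial_i\partial_j(\psi\,y_iy_j)=(y\cdot\nabla+n)(y\cdot\nabla+n+1)\psi .
\]
Hence $S(H')=0$ on $\{s>1\}$. The field $H'$ is admissible along the facets of $\cC$, because $y$ is tangent to them. The vector field $H'\xi=\Theta(s)y/s$ vanishes to second order at $s=1$, so this hypersurface contributes no boundary term. Therefore $\int H':D^2g=\int g\,d(\sigma-\sigma')$.

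Next choose a smooth function $\vartheta\geq0$ on $\R^n\setminus\{0\}$ which is homogeneous of degree $-n$, is supported in $\operatorname{int}\cC$, and has integral one over the unit sphere. Put $K(y)=\vartheta(y)\,y\otimes y$ and
\[
H''(y)=\int K(y-p)\,d\sigma'(p)\geq0 .
\]
This is supported in $P$, since $P+\cC\subset P$. In polar coordinates,
\begin{equation}\label{eq:rays}
\int H'':D^2g\,dy=\int d\sigma'(p)\int_{S^{n-1}}\vartheta(\theta)\,d\theta\int_0^\infty\tau\,\frac{d^2}{d\tau^2}g(p+\tau\theta)\,d\tau=\int g\,d\sigma' .
\end{equation}
If $K(y-p)\neq0$ then $\ell_i(y)\geq c|y-p|$ for all $i$, so $|y-p|\leq C\dd(y)$. As $|K|\leq C|y|^{2-n}$, we get $|H''|\leq C\dd$, and so $H''\leq CV^{-1}$. On $\{s\geq2\}$ the field $H''$ is smooth, is supported where $\dd\geq cs$, and satisfies $|D^kH''|\leq C_ks^{2-n-k}$. The remaining bounds follow from $|y\otimes y|_V=s$.
\end{proof}

\subsection{The approximating equations}
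Fix a smooth function $0\leq\chi\leq1$ which equals one on $[0,1/2]$ and zero on $[1,\infty)$. On $P_R$ put
\[
H_t=V^{-1}+t\,\chi(s/R)\,(H-V^{-1})\geq0,\qquad0\leq t\leq1 .
\]
Let $A_1$ be zero on $\{s\leq R/2\}$ and equal to $S(H_1)$ on $\{s\geq2\}$; these definitions agree on the overlap. Put $A_t=(1-t)S(V^{-1})+tA_1$. This function is smooth on $P_R$, and scaling shows that
\begin{equation}\label{eq:A}
|D^kA_t|\leq C_k\,s^{-1-k}.
\end{equation}
By Lemma~\ref{lem:formal}, \eqref{eq:ibp} and a partition of unity,
\begin{equation}\label{eq:Ht}
\int_{P_R}H_t:D^2g\,dy=\int_{\partial P_R}g\,d\sigma-\int_{P_R}A_t\,g\,dy\qquad\text{for }g\in C^\infty(P_R).
\end{equation}
We study symplectic potentials $u$ on $P_R$ such that
\begin{equation}\label{eq:path}
S(U^{-1})=A_t .
\end{equation}
At $t=0$ the potential $v$ is a solution. At $t=1$ a solution is scalar-flat on $\{s\leq R/2\}$. Until Section~\ref{sec:exist}, $u$ denotes any solution of \eqref{eq:path}, and $f=u-v\in C^\infty(P_R)$. All constants are independent of $t$.

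\begin{prop}\label{prop:energy}
After adding an affine function to $u$, we have for all $\rho\geq1$
\[
\int_{Q_\rho}U^{-1}:V\,dy\leq C\rho^n,\qquad\int_{Q_\rho}|f|\,dy\leq C\rho^{1+n/2}.
\]
\end{prop}
\begin{proof}
\textbf{Step 1: The energy.} Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $U$ relative to $V$, and put
\[
\cE=U^{-1}:V+V^{-1}:U-2n=\sum\frac{(\lambda_i-1)^2}{\lambda_i}.
\]
Since $|\lambda-1|\leq(\lambda-1)^2/\lambda+|\lambda-1|/\sqrt\lambda$, we have
\begin{equation}\label{eq:lam}
\sum|\lambda_i-1|\leq\cE+\sqrt{n\cE}.
\end{equation}
Let $E=H_t-V^{-1}$. Subtracting \eqref{eq:ibp} for $U^{-1}$ from \eqref{eq:Ht}, with $g=f$, gives
\[
\int_{P_R}\big(\cE+E:(U-V)\big)\,dy=0 .
\]
Choose $\rho_0\geq2$, a power of $2$, such that $|E|_V\leq1/4$ on $\{s\geq\rho_0\}$. On this set the integrand is at least $\cE/2-n|E|_V^2$, by \eqref{eq:lam}. Moreover $|E|_V^2\leq Cs^{2-2n}$, which is integrable at infinity because $n\geq3$. On $Q_{\rho_0}$ the integrand equals $U^{-1}:V+H_t:U-n-H_t:V$, and $H_t:V\leq C$. Hence
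\begin{equation}\label{eq:energy}
\int_{\{s\geq\rho_0\}}\cE\,dy+\int_{Q_{\rho_0}}\big(U^{-1}:V+H_t:U\big)\,dy\leq C .
\end{equation}
This proves the first claim.

\textbf{Step 2: The exterior region.} Cover $\{s\geq\rho_0\}$ by the sets $\mathcal A_\rho=\cC\cap\{\rho\leq s\leq4\rho\}$, for dyadic $\rho\in[\rho_0,R/4]$, together with $\mathcal A_{R/2}=P_R\cap\{s\geq R/2\}$. These are dilates of two fixed convex sets. On a bounded convex set $\mathcal A$ one has the weighted Poincar\'e inequality \cite{BS}
\[
\inf_{a\in\R}\int_{\mathcal A}|g-a|\leq C\int_{\mathcal A}\operatorname{dist}(\cdot,\partial\mathcal A)\,|Dg| .
\]
We apply it to $Df$, and then use the usual Poincar\'e inequality. By \eqref{eq:v}, \eqref{eq:lam} and \eqref{eq:energy}, there are affine functions $l_\rho$ with
\[
\int_{\mathcal A_\rho}|f-l_\rho|\leq C\rho\int_{\mathcal A_\rho}\dd\,|D^2f|\leq C\rho\int_{\mathcal A_\rho}\sum|\lambda_i-1|\leq C\rho^{1+n/2}.
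\]
Comparing on overlaps gives $|l_\rho-l_{2\rho}|\leq C\rho^{1-n/2}$ on $Q_{4\rho}$. Normalize $u$ so that $l_{R/2}=0$. Since $n\geq3$, summation gives $|l_\rho|\leq C\rho^{1-n/2}$ on $Q_{4\rho}$. So $\int_{\mathcal A_\rho}|f|\leq C\rho^{1+n/2}$.

\textbf{Step 3: The core.} By Step 2 and convexity, $u$ and $\nabla u$ are bounded on each fixed compact subset of the interior of $\cC\cap\{s\geq\rho_0\}$. In particular $u\geq-C$ on $Q_{\rho_0}$. Fix $\tau_0$ so that $p+\tau_0\theta$ lies in such a subset whenever $p\in\supp\sigma'$ and $\theta\in S^{n-1}\cap\supp\vartheta$. Then
\[
u(p)\leq C+\int_0^{\tau_0}\tau\frac{d^2}{d\tau^2}u(p+\tau\theta)\,d\tau .
\]
We integrate as in \eqref{eq:rays}. Since $H''\leq CV^{-1}$, and $H''\leq CH_t$ on $Q_{\rho_0}$, the estimate \eqref{eq:energy} gives $\int u\,d\sigma'\leq C$.

Every point of $Q_{\rho_0}$ lies on a ray from the origin, between a compact facet of $P$ and $\mathcal A_{\rho_0}$. These rays are uniformly transverse to the compact facets. By convexity along them,
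\[
\int_{Q_{\rho_0}}u_+\leq C\int u_+\,d\sigma'+C\int_{\mathcal A_{\rho_0}}u_+\leq C .
\]
Summing this and the bounds of Step 2 proves the second claim.
\end{proof}

From now on $u$ is normalized so that Proposition~\ref{prop:energy} holds.

\section{The $C^0$ Estimate}\label{sec:C0}

\begin{prop}\label{prop:C0}
We have $|f|\leq Cs^{7/8}$ on $P_R$, and for $1\leq\rho\leq R$,
\[
\int_{Q_\rho}e^{c|\nabla u-\xi\log\rho|}\,dy\leq C\rho^n .
\]
\end{prop}

The proof is given at the end of the section. Put
\[
m=2+\sup_{P_R}s^{-7/8}|f| .
\]
The constants below do not depend on $m$. A convex function and its gradient are controlled at the centre of a ball by the $L^1$ norm on the ball. So Proposition~\ref{prop:energy} and \eqref{eq:v} give, for each $\delta>0$,
\begin{equation}\label{eq:int}
|u-s\log s|\leq C_\delta s,\qquad|\nabla u-\xi\log s|\leq C_\delta\qquad\text{on }\{\dd\geq\delta s\}.
\end{equation}

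Fix $y_*\in\operatorname{int}\cC$ with $s(y_*)=1$, and let $q=Ry_*$. For $p\in\partial P_R$ consider the ray $p_\tau=p+\frac\tau R(q-p)$, $0\leq\tau\leq R$. Since $\ell_i(q)\asymp R$ for all $i$,
\begin{equation}\label{eq:raygeom}
\dd(p_\tau)\geq c\tau,\qquad s(p_\tau)\asymp s(p)+\tau,\qquad dy\leq C\,d\tau\,d\sigma(p).
\end{equation}
A ray which meets $Q_\rho$ starts in $Q_\rho$.

Let $L_y$ be the affine function tangent to $u$ at an interior point $y$, and define
\[
\kappa(y)=L_y(q)/R .
\]
Along each ray, $\kappa$ increases strictly from $-\infty$ to $u(q)/R$. By \eqref{eq:int},
\begin{equation}\label{eq:kappa}
|\kappa-\log s|\leq C_\delta\qquad\text{on }\{\dd\geq\delta s\}.
\end{equation}
Fix $h_0>0$ such that $\kappa(\rho y_*)>\log\rho-h_0$ for $1\leq\rho\leq R$. For $k\leq\log R-h_0$, let $\tau_k(p)$ be the value of $\tau$ at which $\kappa(p_\tau)=k$. Following \cite{D09}, we truncate $u$ by setting
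\[
u_k=\sup\{L:\ L\text{ affine},\ L\leq u,\ L(q)\geq kR\}.
\]
Then $u_k=u$ on $\{\kappa\geq k\}$. On the segment $0\leq\tau\leq\tau_k(p)$ of a ray, $u_k$ is the tangent line to $u$ at $\tau_k(p)$. In particular $u-u_k$ is non-increasing along rays. Comparing tangent lines gives $u_k(p)-u_{k+b}(p)\geq b\,\tau_k(p)$ for $b>0$. If we put
\[
J_\rho(k)=\int_{\partial P_R\cap Q_\rho}(u-u_k)\,d\sigma ,
\]
then $J_\rho(k)$ increases with $\rho$ and $k$, and \eqref{eq:raygeom} gives
\begin{equation}\label{eq:vol}
|Q_\rho\cap\{\kappa<k\}|\leq\frac Cb\,J_\rho(k+b).
\end{equation}

If $1\leq\rho\leq R$ and $k\leq\log\rho-h_0$, then $u_k\geq L_{\rho y_*}$. By \eqref{eq:int} this implies
\begin{equation}\label{eq:low}
u\geq u_k\geq s\log\rho-C\rho\qquad\text{on }Q_\rho .
\end{equation}
Consequently, for all $\rho\geq1$ and $k\leq\log\min\{\rho,R\}-h_0$,
\begin{equation}\label{eq:crude}
u-u_k\leq Cm\rho\ \text{ on }Q_\rho,\qquad J_\rho(k)\leq Cm\rho^n .
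\end{equation}

The next lemma plays the role of the confinement of sections in \cite[\S5]{CHTX}.

\begin{lem}\label{lem:shadow}
There is a uniform $\Lambda>2$ with the following property. If $\rho\geq m^8$ and $k\leq\log\min\{\rho,R\}-h_0$, then $L_y\leq u_k$ on $Q_\rho$ for every interior point $y\notin Q_{\Lambda\rho}$.
\end{lem}
\begin{proof}
We may assume $\Lambda\rho<R$. Let a hat denote subtraction of $s\log\rho$. Since $\rho\geq m^8$, we have $|f|\leq\max\{s,\rho\}$. By \eqref{eq:v}, $\hat u\leq C\rho$ on $Q_{2\rho}$ and $\hat u(y)\geq s(y)(\log\Lambda-C)$.

Given $y_1\in Q_\rho$, let $y_2=(1-\lambda)y_1+\lambda y$ be the point with $s(y_2)=2\rho$. Then $\rho/s(y)\leq\lambda<1$. For large $\Lambda$,
\[
(1-\lambda)\hat L_y(y_1)\leq\hat u(y_2)-\lambda\hat u(y)\leq(C-\log\Lambda)\rho<0 .
\]
Hence $\hat L_y(y_1)\leq(C-\log\Lambda)\rho$, and the claim follows from \eqref{eq:low}.
\end{proof}

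\begin{lem}\label{lem:rec}
There is a uniform $b\geq1$ such that, if $\rho\geq m^8$ and $k+b\leq\log\min\{\rho,R\}-h_0$, then
\[
J_\rho(k)\leq\Lambda^{-n-1}J_{\Lambda\rho}(k+b)+Cm\,e^{nk}.
\]
\end{lem}
\begin{proof}
Let $\tilde u$ be the supremum of the affine functions which lie below $u$ on $P_R$ and below $u_k$ on $Q_\rho$. It is a bounded, lower semicontinuous, convex function on a polytope, so it is continuous. We have $u_k\leq\tilde u\leq u$, and $\tilde u=u_k$ on $Q_\rho$. By Lemma~\ref{lem:shadow}, every interior point where $\tilde u<u$ lies in $Q_{\Lambda\rho}\cap\{\kappa<k\}$. So Lemma~\ref{lem:compete}, \eqref{eq:vol} and \eqref{eq:A} give
\[
J_\rho(k)\leq\frac CbJ_{\Lambda\rho}(k+b)+C\int_{Q_{\Lambda\rho}}\frac{u-u_k}s\,dy .
\]

Fix $\delta\in(0,1)$. By \eqref{eq:raygeom} and the monotonicity of $u-u_k$, the rays with $\tau_k(p)\leq\delta s(p)$ contribute at most $C\delta J_{\Lambda\rho}(k)$ to the last integral. On any other ray, \eqref{eq:kappa} applies at $\tau=\tau_k(p)$, and shows that $s(p)+\tau_k(p)\leq C_\delta e^k$. So on these rays $u-u_k$ is supported in $Q_{\rho_1}$, where $\rho_1=C_\delta e^k$. If there are any such rays, we may enlarge $C_\delta$ so that $\rho_1\geq1$ and $k\leq\log\rho_1-h_0$. By \eqref{eq:crude} they then contribute at most $Cm\rho_1^n$. It remains to choose $b$ and $\delta$ with $C/b+C\delta\leq\Lambda^{-n-1}$.
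\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C0}]
Let $1\leq\rho\leq R$ and $h\geq2h_0+2$. Put $k=\log\rho-h+1$ and $j=\lfloor h/(2b)\rfloor$, so that $k+jb\leq\log\rho-h/2+1\leq\log\rho-h_0$. Apply Lemma~\ref{lem:rec} $j$ times, starting from the radius $m^8\rho$, and then apply \eqref{eq:crude}. This gives
\[
J_{m^8\rho}(k)\leq C\Lambda^{-(n+1)j}m(\Lambda^jm^8\rho)^n+Cm\,e^{n(k+jb)}\leq Cm^{8n+1}\rho^ne^{-ch}.
\]
By \eqref{eq:vol},
\begin{equation}\label{eq:tail}
|Q_\rho\cap\{\kappa<\log\rho-h\}|\leq Cm^{8n+1}\rho^ne^{-ch}.
\end{equation}

Again let a hat denote subtraction of $s\log\rho$. For an interior point $y\in Q_\rho$, put $y_1=y+\frac\rho R(q-y)$. Then $\dd(y_1)\geq c\rho$ and $s(y_1)\asymp\rho$. By \eqref{eq:int}, $\hat L_y\leq\hat u\leq C\rho$ on a ball of radius $c\rho$ about $y_1$. On the other hand $\hat L_y(y)\geq-C\rho$ by \eqref{eq:low}, and $\hat L_y(q)=R(\kappa(y)-\log\rho)$. So $\hat L_y(y_1)\geq\rho(\kappa(y)-\log\rho-C)$. Comparing the two bounds, we find
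\[
|\nabla\hat u(y)|\leq C+C(\log\rho-\kappa(y))_+ .
\]
With \eqref{eq:tail}, this gives
\begin{equation}\label{eq:expm}
\int_{Q_\rho}e^{c|\nabla\hat u|}\,dy\leq Cm^{8n+1}\rho^n .
\end{equation}

Consider $f_\rho(y)=f(\rho y)/\rho$ on $\rho^{-1}Q_\rho$. These convex sets have bounded diameter and contain balls of a fixed radius. We have $|\nabla\hat v|\leq C+C|\log(\dd/\rho)|$ on $Q_\rho$. So \eqref{eq:expm} implies $\|\nabla f_\rho\|_{L^{2n}}\leq C\log m$, and by Morrey's inequality $[f_\rho]_{C^{1/2}}\leq C\log m$. By Proposition~\ref{prop:energy}, $\|f_\rho\|_{L^1}\leq C\rho^{-n/2}$. Averaging over balls of radius $\rho^{-1/4}$, we obtain
\[
\sup|f_\rho|\leq C\rho^{-1/8}\log m+C\rho^{-n/4}.
\]
This holds for all $1\leq\rho\leq R$, so $m\leq C\log m$. Hence $m\leq C$, and \eqref{eq:expm} gives the second claim.
\end{proof}

\section{The $C^2$ Estimate on Sections}\label{sec: C2}\label{sec:C2}

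Let $\varphi=u^*$ and $\phi=u^*-v^*$. The metric defined by $u$ is $\omega=\omega_v+\ddb\phi$ on $X_R$. Let $y$ and $y'$ be the moment maps of $\omega$ and $\omega_v$.

\begin{lem}\label{lem:compare}
We have $-f(y')\leq\phi\leq-f(y)$ and $s(y)\asymp s(y')$.
\end{lem}
\begin{proof}
The first claim follows from the definition of the Legendre transform. By \eqref{eq:v} and Proposition~\ref{prop:C0}, writing $s=s(y)$ and $s'=s(y')$,
\begin{align*}
(\sqrt s-\sqrt{s'})^2&\leq s\log(s/s')-s+s'\leq v(y)-v(y')-\langle x,y-y'\rangle\\
&\leq f(y')-f(y)\leq C(s+s')^{7/8}.
\end{align*}
Since $s,s'\geq c$, the second claim follows.
\end{proof}

\subsection{A mean value inequality}
Fix $y_0\in\operatorname{int}P_R$, put $x_0=\nabla u(y_0)$, and work in the chart at $y_0$. Define
\[
\hat\omega=\frac\omega\rho,\qquad\hat y=\frac y\rho,\qquad F=\log\det(\hat\omega_{a\bar b}),\qquad h=\frac{\varphi(x)-\langle y_0,x\rangle+u(y_0)}\rho .
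\]
In the chart, norms, volumes and the Laplacian $\Delta=\tr_{\hat\omega}\ddb$ refer to $\hat\omega$. We have $h\geq0$, $h(x_0)=0$ and $\Delta h=n$. The section $\Sigma=\{h\leq1\}$ is a compact subset of $(\C^*)^n$. It may come arbitrarily close to the divisors $\{z_a=0\}$ with $a\leq|I|$, but it stays in a fixed part of the chart.

\begin{lem}\label{lem:section}
The section $\Sigma$ lies in a fixed compact set $\cK\subset\mathcal U_I$. Let $\cK'\subset\mathcal U_I$ be a fixed invariant compact neighbourhood of $\cK$. On $\cK'$ the functions $\hat y$ and $\phi/\rho$ are uniformly bounded, and
\begin{equation}\label{eq:F}
\Delta F=-\hat A(\hat y),
\end{equation}
where $\hat A$ has uniformly bounded derivatives of every order. Moreover, $\int_{\cK'}e^{\alpha F}\hat\omega^n\leq C$ for a uniform $\alpha>0$.
\end{lem}
\begin{proof}
Let $y_1=y_0\pm\delta_1\rho e_a$ be one of the points in \eqref{eq:room}. At $y_0$ and $y_1$ we have $|u-s\log\rho|\leq C\rho$, by Proposition~\ref{prop:C0}. Therefore
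\[
\rho h\geq\langle x,y_1-y_0\rangle-u(y_1)+u(y_0)\geq\pm\delta_1\rho\log|z_a|^2-C\rho .
\]
This gives $\cK$. By Lemmas~\ref{lem:chart} and~\ref{lem:compare}, $s(y)\asymp\rho$ and $|\phi|\leq C\rho$ on $\cK'$. Equation \eqref{eq:F} is \eqref{eq:path}, with $\hat A(\hat y)=\rho A_t(\rho\hat y)$. The bounds on $\hat A$ follow from \eqref{eq:A}.

Finally, $\rho V\geq c$ on the moment image of $\cK'$. By the arithmetic-geometric mean inequality,
\[
e^F\leq C\det(\rho U)^{-1}\prod_a|z_a|^{-2}\leq C(U^{-1}:V)^n\,e^{C|\nabla u-\xi\log\rho|}.
\]
The last claim now follows from Propositions~\ref{prop:energy} and~\ref{prop:C0} and H\"older's inequality.
\end{proof}

We next compare with an auxiliary Monge--Amp\`ere equation, in the manner of \cite{CC,GPT}.

\begin{lem}\label{lem:mv}
There is a uniform $\gamma\in(0,1]$ with the following property. Let $M>0$ and $\tau\geq0$. If $w$ is smooth, $w\leq M$ and $\Delta w\geq-M$ on $\Sigma$, then
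\[
w\leq\tau+Mh+CM\Vol(\Sigma\cap\{w\geq\tau\})^\gamma\qquad\text{on }\Sigma .
\]
\end{lem}
\begin{proof}
Let $\Omega=\Sigma\cap\{w\geq\tau\}$ and $p=1+\alpha/2$. By Lemma~\ref{lem:section} and the Cauchy--Schwarz inequality, the Euclidean $L^p$ norm of $1_\Omega e^F$ is at most $C\Vol(\Omega)^{1/(2p)}$. On a fixed closed ball of $\C^n$ containing $\cK'$, choose a smooth positive function $g\geq1_\Omega e^F$ whose $L^p$ norm is arbitrarily close to that of $1_\Omega e^F$. By \cite{CKNS} there is a smooth plurisubharmonic function $\psi$ on the ball with $\det(\psi_{a\bar b})=g$ and zero boundary values. Ko{\l}odziej's estimate \cite{Ko} gives $-C\|g\|_{L^p}^{1/n}\leq\psi\leq0$.

On $\Omega$ we have $\Delta\psi\geq n(ge^{-F})^{1/n}\geq n$. So $w-Mh+3M\psi$ is strictly subharmonic at the points of $\Omega$. Its maximum over $\Sigma$ is therefore attained on $\partial\Sigma$ or outside $\Omega$. In both cases the maximum is at most $\tau$.
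\end{proof}

\subsection{The volume form}
Put $G=\log(\omega^n/\omega_v^n)\in C^\infty(X_R)$. By Lemma~\ref{lem:chart}, in every chart $F-G$ has uniformly bounded Euclidean derivatives of all orders on $\cK'$. In each of the following arguments we centre the section at a point where a global supremum is almost attained.

\begin{prop}\label{prop:G}
We have $|G|\leq C$.
\end{prop}
\begin{proof}
Let $M=\sup G$, and assume $M\geq1$. Choose $y_0$ with $G(x_0)\geq M-1$. Then $F\leq M+C$ on $\Sigma$, and $\Vol(\Sigma\cap\{F\geq M/2\})\leq Ce^{-\alpha M/2}$. By \eqref{eq:F} and Lemma~\ref{lem:mv},
\[
M-C\leq F(x_0)\leq M/2+CMe^{-\alpha\gamma M/2}.
\]
So $M\leq C$.

Now choose $y_0$ with $G(x_0)\leq\inf G+1$. For a large uniform constant $\lambda$, the function $-F+|z|^2-\lambda h$ is larger at $x_0$ than on $\partial\Sigma$. At its maximum point,
\[
0\geq\hat A+\Delta|z|^2-n\lambda\geq ne^{-F/n}-C .
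\]
So $-F\leq C$ at that point, and hence at $x_0$.
\end{proof}

\subsection{The metric}

\begin{prop}\label{prop:C2}
We have $\omega\asymp\omega_v$ and $s(y)|\nabla G|_\omega^2\leq C$.
\end{prop}
\begin{proof}
\textbf{Step 1: Differential inequalities.} In a chart put
\[
T=\Delta|z|^2,\qquad N=1+e^{F/2}|\nabla F|^2+|\hat y|^2 .
\]
We compute on $\cK'$ in a unitary frame, with $|\nabla F|^2=F_aF_{\bar a}$. The Ricci tensor is $-F_{a\bar b}$. The Bochner formula gives the identity of Chen--Cheng \cite{CC}, here with a flat background:
\[
e^{-F/2}\Delta\big(e^{F/2}|\nabla F|^2\big)=\Big|F_{ab}+\tfrac12F_aF_b\Big|^2+|\Ric|^2+\tfrac12|\nabla F|^2\Delta F+2\operatorname{Re}\langle\nabla\Delta F,\nabla F\rangle .
\]
Let $Z=\sum_i|\nabla\hat y_i|^2$. By \eqref{eq:F}, $|\nabla\Delta F|\leq C\sqrt Z$. Differentiating $\log\det D^2\varphi$ in $x_i$ shows that $\Delta\hat y_i=\langle\nabla F,\nabla\hat y_i\rangle$ up to an additive constant depending only on the chart. So $\Delta|\hat y|^2\geq Z-C|\nabla F|^2-C$. Adding these and using Proposition~\ref{prop:G}, we obtain the first of the inequalities
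\begin{equation}\label{eq:NT}
\Delta N\geq c|\Ric|^2-CN,\qquad\Delta\log T\geq-|\Ric| .
\end{equation}
The second is the Chern--Lu inequality for the identity map to flat $\C^n$.

Let $\eta\geq0$ be a fixed cutoff function, equal to one on $\cK$ and supported in the interior of $\cK'$. Then
\[
2\int\eta|\nabla F|^2\hat\omega^n=\int\big(F^2\Delta\eta-2\eta F\Delta F\big)\hat\omega^n\leq C+C\int_{\supp\eta}\ddb|z|^2\wedge\hat\omega^{n-1}.
\]
The metric $\hat\omega$ has uniformly bounded local potentials on $\cK'$. By the Chern--Levine--Nirenberg inequality, it follows that
\begin{equation}\label{eq:NL1}
\int_\Sigma N\,\hat\omega^n\leq C .
\end{equation}

\textbf{Step 2: A gain for $N$ on a small section.} Let $M$ be the supremum over $X_R$ of
\[
W=s(y)|\nabla G|_\omega^2+\tr_\omega\omega_v .
\]
Suppose that $M$ is large, and choose $y_0$ with $W(x_0)\geq M/2$. Since $|\nabla(F-G)|^2\leq CT$ and $T\geq c$, we have $N+T\asymp W$ on $\cK'$. Apply Lemma~\ref{lem:mv} to $N$, with $CM$ in place of $M$ and with $\tau=\sqrt M$. By \eqref{eq:NT} and \eqref{eq:NL1},
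\[
N\leq B:=CM^{1-\gamma/2}\qquad\text{on }\Sigma'=\{h\leq M^{-\gamma/2}\}.
\]
In particular $T(x_0)\geq cM$.

\textbf{Step 3: The maximum principle.} On $\Sigma'$ consider
\[
w=\log T+\frac NB+|z|^2-\lambda M^{\gamma/2}h .
\]
We have $T\leq CM$ on $\Sigma'$ and $T(x_0)\geq cM$. So for a large uniform $\lambda$, the maximum of $w$ is attained in the interior of $\Sigma'$. At that point \eqref{eq:NT} gives
\[
0\geq-|\Ric|+\frac cB|\Ric|^2-C+T-n\lambda M^{\gamma/2}\geq T-CB-CM^{\gamma/2}.
\]
Comparing the values of $w$ there and at $x_0$, we get
\[
cM\leq T(x_0)\leq C\big(M^{1-\gamma/2}+M^{\gamma/2}\big).
\]
Hence $M\leq C$. Together with Proposition~\ref{prop:G}, this proves both claims.
\end{proof}

\section{Higher Order Estimates and the Existence Theorem}\label{sec:exist}

\begin{prop}\label{prop:high}
For every $k\geq0$ we have $|\nabla^k\phi|\leq C_k\,s(y')^{1-k/2}$ on $X_R$, with respect to $\omega_v$.
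\end{prop}
\begin{proof}
On $\cK'$, the metric $\hat\omega$ is uniformly equivalent to the Euclidean metric, $\phi/\rho$ is bounded, and $F$ is uniformly Lipschitz. The Evans--Krylov estimate for the complex Monge--Amp\`ere equation with H\"older right side \cite{TWWY} bounds $\phi/\rho$ in $C^{2,\alpha'}$ on smaller sets. The components of $\hat y$ are controlled smooth functions plus first derivatives of $\phi/\rho$ along fixed smooth vector fields. So Schauder estimates, applied in turn to \eqref{eq:F} and to $\log\det(\hat\omega_{a\bar b})=F$, bound all derivatives of $\phi/\rho$ on $\cK$. Every point of the open orbit lies in the image of some such set $\cK$. The claim follows by scaling.
\end{proof}

\begin{prop}\label{prop:compact}
For every $t\in[0,1]$, equation \eqref{eq:path} has a solution, unique up to an affine function.
\end{prop}
\begin{proof}
The set of $t$ for which a solution exists contains $0$. It is closed by Propositions~\ref{prop:C2} and~\ref{prop:high}.

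For openness, write the equation on $X_R$ as $\tr_\omega\Ric(\omega)-A_t(y)=0$, for an invariant potential $\phi$ of class $C^{4,\alpha'}$. At a solution, the first order term in the variation of the scalar curvature cancels the variation of $A_t(y)$. The linearization is thus $-\mathcal D^*\mathcal D$, where $\mathcal D=\bar\partial\nabla^{1,0}$; see \cite[Chapter 4]{Sz}. This operator is elliptic and self-adjoint. Its kernel on invariant functions consists of the affine functions of $y$. For $t'$ near $t$, the implicit function theorem and elliptic regularity therefore give a symplectic potential with $S(U^{-1})=A_{t'}+l$ for some affine $l$. Taking $g=l$ in \eqref{eq:ibp} and \eqref{eq:Ht} shows that $\int l^2=0$.

If $u$ and $\tilde u$ are two solutions, then $\int(U^{-1}-\tilde U^{-1}):(U-\tilde U)=0$ by \eqref{eq:ibp}. The integrand is negative wherever $U\neq\tilde U$.
\end{proof}

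\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi_R$ be the potential of the normalized solution at $t=1$. On a given compact subset of $X$ and for large $R$, we have $\omega_v=\omega_\infty$, and $s(y)\leq R/2$ by Lemma~\ref{lem:compare}. So $\omega_\infty+\ddb\phi_R$ is scalar-flat there. By Propositions~\ref{prop:C2} and~\ref{prop:high}, a subsequence of $\phi_R$ converges in $C^\infty_{loc}(X)$. The limit $\phi$ defines a scalar-flat K\"ahler metric and satisfies the first two estimates of the theorem.

By Lemma~\ref{lem:compare}, $|\phi_R|\leq|f(y)|+|f(y')|$. The maps $y$ and $y'$ push $\omega^n$ and $\omega_v^n$ forward to multiples of Lebesgue measure, and $\omega^n\asymp\omega_v^n$. So the third estimate follows from Proposition~\ref{prop:energy}.
\end{proof}

\section{Asymptotics of the Scalar-Flat Metrics}\label{sec:asym}

\begin{proof}[Proof of Theorem~\ref{thm:AC}]
The metric of Theorem~\ref{thm:main} lies in the given class. It is complete, because it is uniformly equivalent to $\omega_\infty$. Rescale the annulus $\{r_0\leq r\leq2r_0\}$ to unit size. On it, $r_0^{-2}\phi$ has uniformly bounded derivatives of all orders, and its $L^1$ norm is $O(r_0^{-n})$. By interpolation, its $C^k$ norm is $O(r_0^{-n+\epsilon})$ for every $k$ and every $\epsilon>0$.
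\end{proof}

For flat cones the rate improves by a standard argument.

\begin{lem}\label{lem:exp}
Suppose that $\ddb(|z|^2+\phi)$ is a scalar-flat K\"ahler metric outside a ball in $\C^n$, where $n\geq3$. Suppose that $\nabla^k\phi=O(|z|^{\delta-k})$ for some $\delta<0$ and all $k$. Then \eqref{eq:exp} holds.
\end{lem}
\begin{proof}
Extend $\phi$ smoothly to $\C^n$, and let $\Delta_0$ be the flat Laplacian. The equation gives
\[
\Delta_0^2\phi=O\big(|\nabla^2\phi||\nabla^4\phi|+|\nabla^3\phi|^2\big)=O(|z|^{2\delta-6}).
\]
By Liouville's theorem, $\phi$ is a constant multiple of $|z|^{4-2n}*\Delta_0^2\phi$. So $\delta$ can be replaced by any number larger than $\max\{2\delta-2,4-2n\}$, the derivatives being controlled by interior estimates. After finitely many steps we have $\delta<5/2-n$, and then $|z|\Delta_0^2\phi$ is integrable. Expanding the kernel of the convolution gives \eqref{eq:exp}.
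\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ALE}]
The flat cone $\C^n/\Gamma$ is toric, and every K\"ahler class of $X$ is compactly supported. Apply Theorem~\ref{thm:AC} and Lemma~\ref{lem:exp}.
\end{proof}

\section{Non-Abelian Quotients}\label{sec:prime}

We first note that Theorem~\ref{thm:ALE} allows one to remove isolated cyclic singularities from an ALE orbifold. This is the gluing construction of Arezzo--Pacard \cite{AP}, in the form given in \cite[Chapter 8]{Sz}. In dimension two it was used in this way in \cite{LV}.

\begin{lem}\label{lem:glue}
Let $Z$ be a scalar-flat K\"ahler orbifold of dimension $n\geq3$ with finitely many singular points, all cyclic. Suppose that outside a compact set it is the exterior of a ball in $\C^n/\Gamma$, and that \eqref{eq:exp} holds. Then a resolution of $Z$ carries a complete scalar-flat K\"ahler metric satisfying \eqref{eq:exp}.
\end{lem}
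\begin{proof}
For each singular point take an ALE manifold from Theorem~\ref{thm:ALE}. Fix $\delta<0$ close to zero. On these manifolds, and on the regular part of $Z$, we use H\"older spaces weighted by powers of $|z|$, both at infinity and at the singular points. On each of them
\[
\mathcal D^*\mathcal D:C^{4,\alpha'}_\delta\to C^{0,\alpha'}_{\delta-4}
\]
is an isomorphism. Indeed, it is Fredholm because $\Delta_0^2$ has no indicial root in $(4-2n,0)$. For the same reason, an element of the kernel extends over the orbifold points and is $O(|z|^{4-2n+\epsilon})$ at infinity. Integration by parts shows that its gradient is holomorphic. A decaying holomorphic vector field vanishes by Hartogs' theorem, so the kernel is zero. The same applies to the dual weight $4-2n-\delta$, so the cokernel is zero.

Shrink l each ALE manifold by a factor $\varepsilon$, and patch the potentials on the annuli $|z|\asymp r_\varepsilon=\varepsilon^{(n-1)/n}$ in normal coordinates. Both potentials are $|z|^2+O(r_\varepsilon^4)$ there. So the scalar curvature of the patched metric is bounded and supported on these annuli. Its norm in $C^{0,\alpha'}_{\delta-4}$ is $O(r_\varepsilon^{4-\delta})$, where the weight is now truncated at $\varepsilon$.

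Patching the above inverses with logarithmic cutoffs, as in \cite[Chapter 8]{Sz}, gives a right inverse of the linearized scalar curvature operator which is bounded independently of $\varepsilon$. On the ball of radius $Cr_\varepsilon^{4-\delta}$ in $C^{4,\alpha'}_\delta$, the nonlinear term has Lipschitz constant $O(\varepsilon^{\delta-2}r_\varepsilon^{4-\delta})$. This tends to zero, because $4(n-1)/n>2$ and $\delta$ is close to zero. The contraction principle gives a scalar-flat metric, and Lemma~\ref{lem:exp} gives its expansion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
We use the classification of spherical space forms \cite[Chapters 5--7]{Wolf}. The irreducible fixed point free representations of $\Gamma$ all have the same degree, which must be $1$ or $n$. If it is $1$, then $\Gamma$ is cyclic and Theorem~\ref{thm:ALE} applies. If it is the odd number $n$, then after conjugation $\Gamma$ is generated by a diagonal normal subgroup $\Gamma_0$ of index $n$ and a scalar multiple of the cyclic permutation of the coordinates. The group $\Gamma_0$ is cyclic, since it is abelian and acts freely.

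By functorial resolution of singularities \cite{Kol}, $\C^n/\Gamma_0$ has a projective toric resolution $X$ to which the permutation lifts. Choose a permutation invariant K\"ahler class, and choose $\zeta$ and $\vartheta$ to be invariant. Then $v$ and $A_1$ are invariant. By the uniqueness in Proposition~\ref{prop:compact}, averaging the solution on $P_R$ over the cyclic permutations changes it only by an affine function. Averaging preserves the estimates of Proposition~\ref{prop:energy}. So the metric of Theorem~\ref{thm:ALE} on $X$ can be taken invariant under $\Gamma/\Gamma_0\cong\Z/n$.

This group has finitely many fixed points on $X$. Indeed, a fixed point lies in the torus orbit of an invariant cone of the fan. As $n$ is prime, such a cone is zero, the diagonal ray, or $n$-dimensional. In the first case the action on the orbit is free. In the last case the orbit is a point. In the middle case the orbit is an $(n-1)$-dimensional torus. A generator acts on it by a translation composed with an automorphism that does not have $1$ as an eigenvalue, so it has finitely many fixed points.

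Thus $X/(\Z/n)$ has only finitely many singular points, all of them cyclic. Lemma~\ref{lem:glue} completes the proof.
\end{proof}

\end{document}
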